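\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\B{\mathbb{B}}
\def\CP{\mathbb{CP}}
\def\I{\mathcal{I}}
\def\m{\mathfrak{m}}
\def\sm{\setminus}
\newcommand{\surj}{\twoheadrightarrow}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title[Hyperbolic groups, normal surfaces, and Serre's problem]
{Hyperbolic groups, normal projective surfaces, and \\ Serre's problem}
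\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a non-elementary hyperbolic group $G$ such that
\emph{every} finitely presented quotient of $G$ is the fundamental
group of a normal complex projective surface with at most one singular
point. It follows that each non-elementary hyperbolic group has a
non-elementary hyperbolic quotient with the same property. We also
characterize the fundamental groups of normal projective varieties in
terms of curves on smooth ones, and show that all of them occur in
dimension two.
\end{abstract}
\maketitle

\section{Introduction and main results}
\label{sect:intro}

\subsection{}
Serre's problem is to decide which finitely presented groups are
fundamental groups of complex projective varieties. The answer depends
on the singularities one allows. Smooth varieties are subject to many
restrictions. For example, no infinite closed $3$-manifold group is
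K\"ahler, by Dimca and Suciu \cite{DS09}, and no hyperbolic
$3$-manifold of finite volume has a quasi-projective fundamental group,
by Friedl and Suciu \cite{FS14}. The corresponding classifications
were completed by Kotschick \cite{Ko13} and by Biswas and Mj
\cite{BM15}. For arbitrary singularities there is no restriction at
all: Simpson \cite{Si11} realized every finitely presented group by an
irreducible projective variety, and Kapovich--Koll\'ar \cite{KK14} and
Kapovich \cite{Ka13} did so with surfaces whose singularities are
simple, but not normal.

Normal varieties lie between these two extremes. Let us call a group
\emph{normal-projective}\/ if it is the fundamental group of a normal
complex projective variety. The known results place these groups close
to the smooth end. Arapura, Dimca and Hain \cite{ADH16} showed that
they have even first Betti number, that they are $1$-formal, and that
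their characteristic varieties obey the structure theorem on which
\cite{FS14} is based. They offer these facts as evidence that
fundamental groups of normal varieties behave like those of smooth ones.

There has been much recent progress on the smooth side. Jiang and Li
\cite{JL26} show that K\"ahler groups are projective, Hu and Wu
\cite{HW26} construct infinite projective groups without non-trivial
finite quotients, and \cite{OAI26} gives a counterexample to the
Shafarevich conjecture. In the constructions known to us, whether smooth
or normal, the relations of the group are dictated by the geometry. One
cannot write down a further relation at will and expect the resulting
group to be realized again.

\subsection{}
Our main theorem says that for normal surfaces one can do exactly this,
provided one starts from the right group.

\begin{theorem}
\label{mainthm}
There is a non-elementary hyperbolic group $G$ such that every finitely
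presented quotient of $G$ is the fundamental group of a normal
projective surface with at most one singular point.

Moreover, there is a smooth projective fivefold $X$ such that every
finitely presented quotient of $G$ is the fundamental group of a normal
projective variety birational to $X$.
\end{theorem}

The group $G$ is a Dehn filling of an arithmetic lattice in $\SU(2,1)$;
see Theorem \ref{thm:precise} for the precise statement. Non-elementary
hyperbolic groups have a vast supply of quotients, and Theorem
\ref{mainthm} turns each finitely presented quotient of $G$ produced by
small cancellation theory into an algebraic surface. The next two
results illustrate this. The first shows that groups like $G$ lie below
every non-elementary hyperbolic group.

\begin{theorem}
\label{mainthmhyp}
Every non-elementary hyperbolic group $H$ has a non-elementary hyperbolic
quotient $\overline{H}$, all of whose finitely presented quotients are
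fundamental groups of normal projective surfaces. If $H$ has no
non-trivial finite normal subgroup, then $H\surj\overline{H}$ can be
chosen to be injective on any given finite subset.
\end{theorem}

\begin{theorem}
\label{mainthmah}
Let $H_1,\dots,H_k$ be finitely presented, acylindrically hyperbolic
groups, and let $R$ be any finitely presented group. There is a normal
projective surface whose fundamental group is a quotient of each $H_i$
and contains $R$.
\end{theorem}

Thus, a property which passes to quotients, and which is enjoyed by at
least one finitely presented, acylindrically hyperbolic group, is
always enjoyed by some infinite normal-projective group.

\subsection{}
The geometric part of the argument gives an exact description of the
normal-projective groups in terms of smooth varieties. Given morphisms
$f_i\colon Z_i\to Y$ from connected, possibly reducible curves, we write
$\ncl{Z_1,\dots,Z_k}$ for the normal subgroup of $\pi_1(Y)$ generated
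by the images of the groups $\pi_1(Z_i)$.

\begin{theorem}
\label{mainthmchar}
For a group $\pi$, the following are equivalent.
\begin{enumerate}
\item \label{c1}
$\pi$ is the fundamental group of a normal projective variety.
\item \label{c2}
$\pi$ is the fundamental group of a normal projective surface.
\item \label{c3}
$\pi\cong\pi_1(Y)/\ncl{Z_1,\dots,Z_k}$, for a smooth projective variety
$Y$ and finitely many morphisms $Z_i\to Y$ from connected projective
curves.
\end{enumerate}
\end{theorem}

The morphisms in \eqref{c3} are arbitrary. They need not be embeddings,
and their images need not be disjoint or contractible.

We stress that the surfaces we construct in Theorem \ref{mainthm} are
singular. We do not know whether that theorem holds for smooth
surfaces; see \S\ref{sect:questions}.

\subsection{}
The proof of Theorem \ref{mainthm} runs as follows. On a suitable ball
quotient $Y$, we find a connected union $D$ of totally geodesic curves
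which carries the whole fundamental group. By group-theoretic Dehn
filling, $\pi_1(Y)$ has a non-elementary hyperbolic quotient $G$ in
which the fundamental group of each normalized component of $D$ becomes
finite. In the cover of $Y$ defined by a quotient of $G$, the preimage
of $D$ is then a connected union of \emph{compact}\/ curves. Any finite
set of relators is carried by finitely many of them, and Theorem
\ref{mainthmchar} allows us to kill the fundamental group of their union.

Several of these ingredients have a history. Chains of compact curves
in infinite covers go back to Nori \cite{No83}, and were studied by
Bogomolov and Katzarkov \cite{BK98} in connection with the Shafarevich
conjecture. Dehn fillings of complex hyperbolic lattices, performed
along cusps, were used by Llosa Isenrich and Py \cite{LP25} to produce
K\"ahler groups. Blowing up points on a curve in order to contract it
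is a classical device. What we add is the use of such chains to impose
arbitrary relations.

\subsection*{Convention.}
We work over $\C$, and fundamental groups are taken in the classical
topology. Varieties are irreducible. A \emph{curve}\/ is a reduced
projective scheme of pure dimension one; it may be singular and
reducible. A hyperbolic group is \emph{non-elementary}\/ if it is not
virtually cyclic.

\section{Fundamental groups, fibers, and curves}
\label{sect:prelim}

\subsection{Morphisms with connected fibers}
We will use the fact that a projective algebraic set admits a
semi-algebraic triangulation, which may be chosen so that a given
algebraic subset is a subcomplex; see \cite[Theorem 9.2.1]{BCR98}. The
following lemma is standard.

\begin{lemma}
\label{lem:fibers}
Let $p\colon Y\to W$ be a surjective morphism between connected, reduced
projective schemes, and suppose all fibers of $p$ are connected. Then
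$p_*\colon\pi_1(Y)\to\pi_1(W)$ is surjective, and its kernel is normally
generated by the images of the fundamental groups of the fibers.
\end{lemma}

\begin{proof}
Since $p$ is proper with connected fibers, the pull-back of a connected
cover of $W$ is connected. Hence $p_*$ is surjective.

Let $K$ be the normal subgroup generated by the images of the fundamental
groups of the fibers. Clearly, $K\subset\ker p_*$. View the cover of $Y$
defined by $K$ as a principal bundle with discrete group $\pi_1(Y)/K$.
It is trivial over each fiber $p^{-1}(w)$, and thus over a neighborhood
which deformation retracts onto that fiber. By properness, it is trivial
over $p^{-1}(U_w)$ for some open neighborhood $U_w$ of $w$. The
transition functions between these trivializations are locally constant,
hence constant on the fibers of $p$. As $p$ is a closed surjection, they
descend to locally constant functions on the sets $U_w\cap U_{w'}$. Our
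bundle is therefore pulled back from $W$, which means that
$\ker p_*\subset K$.
\end{proof}

\subsection{Loops lie on curves}
The next lemma is needed only for the implication
\eqref{c1}$\Rightarrow$\eqref{c3} of Theorem \ref{mainthmchar}.

\begin{lemma}
\label{lem:skeleton}
Let $F$ be a connected, reduced projective scheme of positive dimension.
There is a connected curve $Z\subset F$ such that $\pi_1(Z)\to\pi_1(F)$
is surjective.
\end{lemma}

\begin{proof}
Let $T$ be the $1$-skeleton of a semi-algebraic triangulation of $F$, and
let $Z$ be the complex Zariski closure of $T$. Since $T$ is connected and
$\pi_1(T)\to\pi_1(F)$ is onto, the same is true of $Z$.

The set $T$ is a finite union of points and of arcs in affine charts,
each with a real-analytic, semi-algebraic parametrization by a variable
$t$. Along such an arc, the complex coordinates are analytic functions
which are algebraic over $\C(t)$. They generate a field of transcendence
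degree at most $1$ over $\C$, so the arc lies on a complex algebraic
curve. Thus $Z$ is a curve.
\end{proof}

\section{Contracting curves}
\label{sect:contract}

In this section we prove Theorem \ref{mainthmchar}.

\subsection{Embedded curves}
We begin by contracting disjoint, embedded curves.

\begin{proposition}
\label{prop:contract}
Let $X$ be a smooth projective variety of dimension at least $2$, and
let $Z_1,\dots,Z_k\subset X$ be pairwise disjoint, connected curves.
There is a normal projective variety $W$, birational to $X$ and with at
most $k$ singular points, such that
\[
\pi_1(W)\cong\pi_1(X)/\ncl{Z_1,\dots,Z_k}.
\]
\end{proposition}

\begin{proof}
Let $Z=\bigcup_i Z_i$, with ideal sheaf $\I$. Choose a very ample line
bundle $A$ and an integer $a\ge 1$ such that $\I\otimes A^{a}$ is globally
generated, and put $L=A^{a+1}$. A basis $u_0,\dots,u_N$ of
$H^0(X,\I\otimes L)$ generates $\I\otimes L$. Considering products of
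sections of $\I\otimes A^a$ and of $A$, we see that the map
$[u_0:\dots:u_N]$ is injective on $X\sm Z$.

Let $t\in H^0(X,L)$ be a general section. The zero scheme of $t|_Z$ is a
reduced, finite set $\Sigma$ of smooth points of $Z$. Thus $\Sigma$ is
the base scheme of the linear system spanned by $t,u_0,\dots,u_N$. Let
$b\colon X'\to X$ be the blow-up of $\Sigma$, let $E$ be the exceptional
divisor, and let $Z'=\bigcup_i Z_i'$ be the strict transform of $Z$. The
map $b$ induces isomorphisms $Z_i'\cong Z_i$ and $\pi_1(X')\cong\pi_1(X)$.

Pulling back our sections and dividing by the equation of $E$, we obtain
sections $t',u_0',\dots,u_N'$ which generate the line bundle
$M=b^*L(-E)$. They define a morphism
\[
\varphi=[t':u_0':\dots:u_N']\colon X'\to\CP^{N+1}.
\]
This morphism sends $Z'\sm E$, and therefore $Z'$, to the point
$[1:0:\dots:0]$. It contracts no irreducible curve outside $Z'$. Indeed,
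$\varphi$ is injective on $X'\sm(Z'\cup E)$, and $M$ restricts to
$\mathcal{O}(1)$ on each of the projective spaces making up $E$. Hence
the positive-dimensional connected components of the fibers of $\varphi$
are precisely $Z_1',\dots,Z_k'$.

Let $\psi\colon X'\to W$ be the first map in the Stein factorization of
$\varphi$. The variety $W$ is normal and projective, and the only fibers
of $\psi$ which are not points are the curves $Z_i'$. By Zariski's main
theorem, $\psi$ maps $X'\sm Z'$ isomorphically onto the complement of $k$
points in $W$. The formula for $\pi_1(W)$ follows from Lemma
\ref{lem:fibers}.
\end{proof}

\subsection{Surfaces through a nodal curve}
To lower the dimension, we use a special case of the Bertini theorem of
Kleiman and Altman \cite{KA79}. We include the short argument.

\begin{lemma}
\label{lem:bertini}
Let $X$ be a smooth projective variety of dimension $d\ge 2$, and let
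$Z\subset X$ be a curve whose only singularities are nodes. There is a
smooth projective surface $S$ with $Z\subset S\subset X$ such that
$\pi_1(S)\to\pi_1(X)$ is an isomorphism.
\end{lemma}

\begin{proof}
Suppose $d\ge3$. Let $L$ be an ample line bundle such that
$\I\otimes L$ is globally generated, where $\I$ is the ideal sheaf of $Z$.
Put $V=H^0(X,\I\otimes L)$. By Bertini's theorem, the divisor of a general
element of $V$ is smooth away from $Z$.

For $z\in Z$, the natural map from $V$ to
$\big((\I_z+\m_z^2)/\m_z^2\big)\otimes L_z$ is onto, and its kernel consists
of the sections whose divisor is singular at $z$. This kernel has
codimension $d-1\ge2$ if $z$ is a smooth point of $Z$, and codimension
$d-2\ge1$ if $z$ is a node. The smooth points form a one-dimensional
family, and the nodes are finite in number. So the divisor of a general
element of $V$ is smooth everywhere.

By the Lefschetz hyperplane theorem, this divisor is connected, and its
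inclusion into $X$ induces an isomorphism on $\pi_1$. We conclude by
induction on $d$.
\end{proof}

\subsection{Arbitrary curves}
We can now dispense with all assumptions on the curves.

\begin{theorem}
\label{thm:kill}
Let $Y$ be a smooth projective variety, and let $f_i\colon Z_i\to Y$,
$1\le i\le k$, be morphisms from connected curves. Then
$\pi_1(Y)/\ncl{Z_1,\dots,Z_k}$ is the fundamental group of
\begin{enumerate}
\item a normal projective variety birational to $Y\times\CP^3$, and of
\item a normal projective surface,
\end{enumerate}
each having at most $k$ singular points.
\end{theorem}

\begin{proof}
We first replace $Z_i$ by a nodal curve. Start with the normalization of
$Z_i$. For each singular point $z\in Z_i$, add a copy of $\CP^1$, and glue
the preimages of $z$ to distinct points of this copy. The result is a
connected nodal curve $Z_i^+$. Collapsing the added lines defines a
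surjective morphism $Z_i^+\to Z_i$ with connected fibers, which is onto on
$\pi_1$ by Lemma \ref{lem:fibers}. Hence we may assume that each $Z_i$ is
nodal.

Let $Z$ be the disjoint union of the $Z_i$, and let $f\colon Z\to Y$ be
the morphism given by the $f_i$. By generic projection, the nodal curve
$Z$ has an embedding $\iota$ into $\CP^3$. Then $(f,\iota)$ embeds $Z$ into
$X=Y\times\CP^3$, and the projection $X\to Y$ induces an isomorphism on
$\pi_1$. Applying Proposition \ref{prop:contract} to $Z\subset X$ proves the
first claim. Applying it to $Z\subset S$, with $S$ as in Lemma
\ref{lem:bertini}, proves the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthmchar}]
Theorem \ref{thm:kill} gives \eqref{c3}$\Rightarrow$\eqref{c2}, and
\eqref{c2}$\Rightarrow$\eqref{c1} is trivial.

Suppose $\pi=\pi_1(W)$, with $W$ normal and projective, and let
$p\colon Y\to W$ be a projective resolution of singularities. The fibers
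of $p$ are connected, since $W$ is normal. By Lemma \ref{lem:fibers}, the
map $p_*$ is onto. Both $\pi_1(Y)$ and $\pi$ are finitely presented, so
$\ker p_*$ is normally generated by finitely many elements. Using Lemma
\ref{lem:fibers} again, we see that it is normally generated by the images
of the fundamental groups of finitely many positive-dimensional fibers.
Lemma \ref{lem:skeleton} replaces each of these fibers by a connected
curve, and this proves \eqref{c3}.
\end{proof}

\section{Imposing arbitrary relations}
\label{sect:relations}

By Lemma \ref{lem:skeleton}, any loop in a projective variety can be moved
onto a curve. Killing that curve, though, usually kills far more than the
loop. We now describe a situation in which nothing else is lost.

\begin{theorem}
\label{thm:criterion}
Let $Y$ be a smooth projective variety, and let $D\subset Y$ be a
connected curve such that $\pi_1(D)\to\pi_1(Y)$ is surjective. Let
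$\rho\colon\pi_1(Y)\surj Q$ be an epimorphism onto a finitely presented
group. Suppose that, for the normalization $C$ of each irreducible
component of $D$, the image of $\pi_1(C)$ in $Q$ is finite.

Then $\ker\rho=\ncl{Z}$, for a morphism $Z\to Y$ from a single connected
curve. In particular, $Q$ is the fundamental group of a normal projective
surface, and of a normal projective variety birational to $Y\times\CP^3$,
each with at most one singular point.
\end{theorem}

\begin{proof}
Fix a base point $y\in D$. Let $(\widehat{Y},\hat y)\to(Y,y)$ be the Galois
cover with fundamental group $\ker\rho$, and let
$\widehat{D}\subset\widehat{Y}$ be the preimage of $D$. This is a closed
analytic subset of pure dimension one.

Let $C$ be the normalization of a component of $D$. By hypothesis, each
connected component of $C\times_Y\widehat{Y}$ is a finite cover of $C$. As
$C$ varies, the images of these covers in $\widehat{Y}$ are the irreducible
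components of $\widehat{D}$. So all irreducible components of $\widehat{D}$
are compact.

Since $\pi_1(Y)$ is finitely generated and $Q$ is finitely presented,
$\ker\rho$ is the normal closure of finitely many elements
$r_1,\dots,r_l$, with $l\ge1$. Represent them by loops in $D$ based at $y$.
These loops lift to closed loops in $\widehat{D}$ based at $\hat y$; let $T$
be the union of the lifted loops. The set $T$ is compact and connected.
The irreducible components of an analytic set form a locally finite
family, so only finitely many components of $\widehat{D}$ meet $T$. Let $Z$
be their union.

Then $Z$ is a compact, connected complex space of pure dimension one. It is
therefore a projective curve, and by GAGA the projection $Z\to Y$ is a
morphism. The image of $\pi_1(Z,\hat y)$ in $\pi_1(Y,y)$ lies in $\ker\rho$,
because $Z\subset\widehat{Y}$. It contains $r_1,\dots,r_l$, because
$T\subset Z$. Hence $\ncl{Z}=\ker\rho$. The last assertion is the case
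$k=1$ of Theorem \ref{thm:kill}.
\end{proof}

The finiteness hypothesis on $Q$ is inherited by all its quotients. To
prove Theorem \ref{mainthm}, it thus remains to find one instance of this
situation in which $Q$ is non-elementary hyperbolic.

\section{Dehn fillings of complex hyperbolic lattices}
\label{sect:filling}

\subsection{Group-theoretic Dehn filling}
A family $P_0,\dots,P_r$ of subgroups of a group $\Lambda$ is
\emph{malnormal}\/ if $\lambda P_i\lambda^{-1}\cap P_j\ne\{1\}$ implies that
$i=j$ and $\lambda\in P_i$. By a theorem of Bowditch
\cite[Theorem 7.11]{Bo12}, a hyperbolic group is hyperbolic relative to any
finite, malnormal family of quasi-convex subgroups. Combining this with
Osin's filling theorem \cite[Theorem 1.1 and Corollary 1.2]{Os07} gives the
following statement.

\begin{theorem}
\label{thm:osin}
Let $\Lambda$ be a hyperbolic group, and let $P_0,\dots,P_r$ be a malnormal
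family of quasi-convex subgroups. There is a finite set
$\mathcal{F}\subset\Lambda\sm\{1\}$ with the following property. If
$N_i\lhd P_i$ are normal subgroups disjoint from $\mathcal{F}$, then each
$P_i/N_i$ embeds into $\Lambda/\ncl{N_0,\dots,N_r}$. If, in addition, all the
groups $P_i/N_i$ are hyperbolic, then so is $\Lambda/\ncl{N_0,\dots,N_r}$.
\end{theorem}

Here, as usual, $\ncl{N_0,\dots,N_r}$ denotes the normal closure in
$\Lambda$.

\subsection{Rational lines in the ball}
\label{subsec:ball}
Let $K\subset\C$ be a totally imaginary quadratic extension of a totally
real number field $K_0\ne\Q$, and let $n\ge2$. Let $h$ be a Hermitian form
on $K^{n+1}$ which has signature $(n,1)$ at the given real place of $K_0$ and
is definite at all the others. For instance, we may take $n=2$ and
\begin{equation}
\label{eq:form}
K=\Q(\sqrt2,i),\qquad h(z)=|z_1|^2+|z_2|^2-\sqrt2\,|z_3|^2 .
\end{equation}

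Let $\B\subset\CP^n$ be the ball of $h$-negative lines, with its complex
hyperbolic metric. Fix a torsion-free subgroup $\Lambda$ of finite index in
$\SU(h)\cap\SL_{n+1}(\mathcal{O}_K)$. The $K_0$-group $\SU(h)$ is
anisotropic, since $h$ is definite at some place. By the compactness
criterion for arithmetic groups \cite{BHC62}, the group $\Lambda$ acts
cocompactly on $\B$; the action is also free and properly discontinuous.
Hence $\Lambda$ is a hyperbolic group, and by Kodaira's embedding theorem,
\[
Y=\Lambda\backslash\B
\]
is a smooth projective variety with fundamental group $\Lambda$.

By a \emph{rational line}\/ we mean a disk
$\ell=\mathbb{P}(V\otimes_K\C)\cap\B$, where $V\subset K^{n+1}$ is a
two-dimensional subspace containing a negative vector. Such a disk is
closed and convex in $\B$. We denote by $P_\ell$ its stabilizer in
$\Lambda$. We also fix a point $o\in\B$ represented by a vector in
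$K^{n+1}$.

\begin{lemma}
\label{lem:lines}
The rational lines have the following properties.
\begin{enumerate}
\item \label{l1}
The group $P_\ell$ acts cocompactly on $\ell$. In particular, it is
quasi-convex in $\Lambda$, and it is the fundamental group of a closed
surface of genus at least two.
\item \label{l2}
If $\ell\ne\ell'$, then $P_\ell\cap P_{\ell'}=\{1\}$.
\item \label{l3}
There are infinitely many $\Lambda$-orbits of rational lines.
\end{enumerate}
\end{lemma}

\begin{proof}
The form $h|_V$ has signature $(1,1)$ at the given place and is definite at
the others. Letting $\SU(h|_V)$ act trivially on $V^\perp$, we may view it
as a $K_0$-subgroup of $\SU(h)$. Its intersection with $\Lambda$ is an
arithmetic subgroup, which acts cocompactly on $\ell$, again by
\cite{BHC62}. This proves \eqref{l1}.

A non-trivial element of $\Lambda$ is a hyperbolic isometry of $\B$ with a
unique axis. This axis lies in every non-empty, closed, convex, invariant
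subset; see \cite[Proposition II.6.2]{BH99}. Since distinct projective
lines share at most one point, \eqref{l2} follows.

Suppose $o\in\lambda\ell$, with $\lambda\in\Lambda$. By \eqref{l1}, after
changing $\lambda$ within the coset $\lambda P_\ell$, we may assume that
$\lambda^{-1}o$ lies in a fixed compact subset of $\ell$. This leaves
finitely many possibilities for $\lambda$. So each orbit contains only
finitely many lines through $o$. Since $n\ge2$, there are infinitely many
rational lines through $o$, and \eqref{l3} follows.
\end{proof}

\subsection{The group $G$}
Let $s_1,\dots,s_m$ be non-trivial elements which generate $\Lambda$. The
points $o$ and $s_jo$ are distinct and are represented by vectors in
$K^{n+1}$, so they lie on a unique rational line $\ell_j$. For an integer
$q\ge1$, let $\Lambda(q)\lhd\Lambda$ be the subgroup of matrices congruent to
the identity modulo $q$, and put
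\begin{equation}
\label{eq:G}
G_q=\Lambda\big/\ncl{\,P_{\ell_1}\cap\Lambda(q),\,\dots,\,
P_{\ell_m}\cap\Lambda(q)\,}.
\end{equation}
As $\Lambda(q)$ has finite index in $\Lambda$, each $P_{\ell_j}$ has finite
image in $G_q$.

We can now prove Theorem \ref{mainthm}, in the following more precise form.

\begin{theorem}
\label{thm:precise}
With notation as above, the following hold.
\begin{enumerate}
\item \label{g1}
For all sufficiently large $q$, the group $G_q$ is non-elementary
hyperbolic.
\item \label{g2}
Every finitely presented quotient of $G_q$ is the fundamental group of a
normal projective surface, and of a normal projective variety birational to
$Y\times\CP^3$, each with at most one singular point.
\end{enumerate}
\end{theorem}

\begin{proof}
After renumbering, we may assume that $\ell_1,\dots,\ell_r$ represent the
distinct $\Lambda$-orbits among $\ell_1,\dots,\ell_m$. Since $\Lambda(q)$ is
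normal, the normal closure in \eqref{eq:G} is unchanged if we retain only
the first $r$ subgroups. By Lemma \ref{lem:lines}\eqref{l3}, there is a
rational line $\ell_0$ in none of these orbits. Set $P_i=P_{\ell_i}$, for
$0\le i\le r$.

These subgroups are quasi-convex by Lemma \ref{lem:lines}\eqref{l1}. If
$\lambda P_i\lambda^{-1}\cap P_j\ne\{1\}$, then $\lambda\ell_i=\ell_j$ by Lemma
\ref{lem:lines}\eqref{l2}, whence $i=j$ and $\lambda\in P_i$. So the family is
malnormal. Let $\mathcal{F}$ be the finite set provided by Theorem
\ref{thm:osin}. A non-trivial element of $\Lambda$ belongs to $\Lambda(q)$ for
only finitely many $q$. Thus $\Lambda(q)\cap\mathcal{F}=\emptyset$ for all
large $q$, and the theorem applies to
\[
N_0=\{1\},\qquad N_i=P_i\cap\Lambda(q)\quad(1\le i\le r).
\]
The groups $P_i/N_i$ are finite for $i\ge1$, and $P_0/N_0$ is a surface group
of genus at least two. All of them are hyperbolic. Hence $G_q$ is hyperbolic
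and contains $P_0$, which proves \eqref{g1}.

For $1\le j\le m$, let $D_j\subset Y$ be the image of $\ell_j$. It is the image
of the compact Riemann surface $P_{\ell_j}\backslash\ell_j$ under a
non-constant holomorphic map, and so it is an irreducible curve. All the $D_j$
pass through the image of $o$, so the curve $D=\bigcup_j D_j$ is connected.
The geodesic from $o$ to $s_jo$ lies in $\ell_j$, and projects to a loop in $D$
representing $s_j$. Therefore $\pi_1(D)\to\pi_1(Y)$ is surjective.

Let $C_j$ be the normalization of $D_j$. The map
$P_{\ell_j}\backslash\ell_j\to D_j$ factors through a non-constant map to $C_j$,
whose image on fundamental groups has finite index. Hence the image of
$\pi_1(C_j)$ in $\Lambda$ contains a conjugate of $P_{\ell_j}$ as a subgroup of
finite index. It follows that $\pi_1(C_j)$ has finite image in $G_q$, and thus
in every quotient of $G_q$. Claim \eqref{g2} is now a consequence of Theorem
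\ref{thm:criterion}.
\end{proof}

Taking the form \eqref{eq:form}, a large integer $q$, and $X=Y\times\CP^3$, we
obtain Theorem \ref{mainthm}.

\subsection{Comparison with the known restrictions}
The obstructions of \cite{FS14} and \cite{ADH16} come from Alexander
polynomials, characteristic varieties, and Malcev Lie algebras, computed for a
group or for its finite-index subgroups. The next result explains why they
cannot exclude any quotient of $G_q$.

\begin{proposition}
\label{prop:b1}
Every finite-index subgroup of $G_q$ has finite abelianization. The same is
therefore true for all quotients of $G_q$.
\end{proposition}

\begin{proof}
Let $\Lambda'\subset\Lambda$ be the preimage of a finite-index subgroup
$G'\subset G_q$, and let $\phi\colon\Lambda'\to\R$ be a homomorphism which
factors through $G'$. By Hodge theory, $\phi$ is represented by the real part
of a holomorphic $1$-form on $\Lambda'\backslash\B$. Integrating, we get a
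pluriharmonic function $u\colon\B\to\R$ with $u(\lambda x)=u(x)+\phi(\lambda)$
for $\lambda\in\Lambda'$.

Let $\ell=\lambda\ell_j$, where $\lambda\in\Lambda$ and $1\le j\le m$. The group
$P_\ell$ has finite image in $G_q$, so a finite-index subgroup of $P_\ell$ lies
in $\ker\phi$. Thus $u|_\ell$ descends to a harmonic function on a compact
Riemann surface, and must be constant. In particular,
$u(\lambda o)=u(\lambda s_jo)$ for all $\lambda$ and $j$. Hence $u$ is constant on
the orbit $\Lambda o$, and $\phi=0$.
\end{proof}

\section{Quotients of hyperbolic groups}
\label{sect:quotients}

Throughout this section, $G$ is a group as in Theorem \ref{mainthm}. We deduce
Theorems \ref{mainthmhyp} and \ref{mainthmah} by the standard technique of
common quotients.

\subsection{Hyperbolic groups}
We need the following special case of a theorem of Olshanskii
\cite[Theorems 1 and 2]{Ol93}.

\begin{theorem}
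\label{thm:olshanskii}
Let $\Gamma$ be a hyperbolic group, let $M\subset\Gamma$ be a finite set, and let
$A_1,A_2\subset\Gamma$ be non-elementary subgroups, neither of which normalizes a
non-trivial finite subgroup of $\Gamma$. There is an epimorphism from $\Gamma$ to a
non-elementary hyperbolic group which is injective on $M$ and is surjective on
each of $A_1$ and $A_2$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{mainthmhyp}]
Let $A_1$ and $A_2$ be the quotients of $G$ and $H$ by their maximal finite normal
subgroups. These are non-elementary hyperbolic groups without non-trivial finite
normal subgroups, and $\Gamma=A_1*A_2$ is hyperbolic.

A non-trivial finite subgroup $F\subset\Gamma$ fixes a unique vertex of the
Bass--Serre tree. If $A_i$ normalized $F$, it would fix that vertex, and $F$ would
be a normal subgroup of $A_i$. This is impossible, so Theorem \ref{thm:olshanskii}
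applies. It yields a non-elementary hyperbolic group $\overline{H}$ which is a
quotient of both $G$ and $H$, such that $A_2\surj\overline{H}$ is injective on a
prescribed finite set. The quotients of $\overline{H}$ are quotients of $G$, and so
Theorem \ref{mainthm} applies to those which are finitely presented. Finally,
$A_2=H$ if $H$ has no non-trivial finite normal subgroup.
\end{proof}

By \cite{FS14}, the fundamental group of a closed hyperbolic $3$-manifold is not
that of any smooth quasi-projective variety. Theorem \ref{mainthmhyp} shows that it
is nonetheless a limit of hyperbolic fundamental groups of normal surfaces.

\begin{corollary}
\label{cor:3mfd}
Let $N$ be a closed hyperbolic $3$-manifold. For every finite set
$M\subset\pi_1(N)$, there is a normal projective surface $W$ with non-elementary
hyperbolic fundamental group, and an epimorphism $\pi_1(N)\surj\pi_1(W)$ which is
injective on $M$.
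\end{corollary}

\subsection{Acylindrically hyperbolic groups}
This class contains the non-elementary hyperbolic groups, and we use two facts
about it. First, any two finitely generated, acylindrically hyperbolic groups have a
common acylindrically hyperbolic quotient; this is due to Hull
\cite[Corollary 7.4]{Hu16}. Second, every countable group embeds into some quotient
of any given acylindrically hyperbolic group; this is due to Dahmani, Guirardel and
Osin \cite{DGO17}, see also \cite[Theorem 8.1]{Os16}.

\begin{proof}[Proof of Theorem \ref{mainthmah}]
Applying the first fact $k$ times, and then the second, we obtain a group $B$ which
contains $R$ and is a quotient of each of $G,H_1,\dots,H_k$. The group $B$ need not
be finitely presented. Enumerate the kernel of $G\surj B$ as $g_1,g_2,\dots$, and
put $B_t=G/\ncl{g_1,\dots,g_t}$. These groups are finitely presented, and their
direct limit is $B$.

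Since $R$ and the $H_i$ are finitely presented, the maps $R\to B$ and $H_i\to B$ lift
to $B_t$ for some $t$. The lift $R\to B_t$ is injective, because $R\to B$ is. Each
member of a finite generating set of $G$ has the same image in $B$ as some element of
$H_i$. After increasing $t$, these finitely many equalities hold in $B_t$, so that
all the maps $H_i\to B_t$ are onto. By Theorem \ref{mainthm}, the group $B_t$ is the
fundamental group of a normal projective surface.
\end{proof}

\begin{example}
\label{ex:higman}
Let $H_1$ be a cocompact lattice in $\Sp(2,1)$, let $H_2$ be Higman's group, which is
acylindrically hyperbolic by \cite{MO15}, and let $H_3$ be the free group of rank two.
We conclude that every finitely presented group embeds into the fundamental group of
a normal projective surface which is generated by two elements, has Kazhdan's
property (T), and has no non-trivial finite quotient.
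\end{example}

\section{Open questions}
\label{sect:questions}

The main question left open is whether the singular point can be avoided.

\begin{question}
\label{quest:smooth}
Is there a non-elementary hyperbolic group all of whose finitely presented quotients
are K\"ahler? Does every non-elementary hyperbolic group have at least one infinite
K\"ahler quotient?
\end{question}

The exceptional curves in our construction have components of genus at least two, so
the resulting singularities are neither rational nor log canonical. Resolving log
terminal singularities does not change the fundamental group, by a theorem of Takayama
\cite{Ta03}. For such singularities, then, the analog of the first assertion of Theorem
\ref{mainthm} is the same as for smooth varieties. The next case is the first in which
our method could help, since a cycle of rational curves can be contracted to a cusp
singularity.

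\begin{question}
\label{quest:lc}
Does the first assertion of Theorem \ref{mainthm} hold for surfaces with log canonical
singularities, if several singular points are allowed?
\end{question}

Finally, Theorem \ref{mainthm} offers a purely group-theoretic approach to some
realization problems for normal surfaces. Here is one, close in spirit to the study of
K\"ahler $3$-manifold groups. By Proposition \ref{prop:b1}, a group as below could not
be virtually a surface group.

\begin{question}
\label{quest:cd}
Does some $G_q$ have an infinite, finitely presented quotient of rational cohomological
dimension at most three?
\end{question}

\end{document}
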